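\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}^1(\mathbb{Q})}
\newcommand{\V}{\mathcal{V}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\alg}{\mathrm{alg}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Periods of cusp forms and twists of $5$-power conductor]{On the reduction of periods of holomorphic cusp forms and twists of $5$-power conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67 (primary), and 11R23 (secondary)}

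\begin{abstract}
We prove analogues for cusp forms of the theorems of Ferrero--Washington and of Washington in the $5$-power cyclotomic tower. Let $f$ be an ordinary newform of even weight $k$, trivial character and any level, which is residually irreducible at a prime above $5$. We show that the $\mu$-invariant vanishes on at least three of the four branches $\omega^i$ of its $5$-adic $L$-function, including both with $i\equiv k/2 \pmod 2$. For elliptic curves this controls the minus part of the Selmer group over $\Q(\mu_{5^\infty})$. We also show, under mild conditions, that all but finitely many odd twists of $5$-power conductor have a central value that is a unit at a given prime of norm $\not\equiv\pm1\pmod{20}$. The proofs combine symmetries of the twists with a short argument showing that the periods at the cusps $a/p^n$ cannot be constant modulo a prime.
\end{abstract}
\maketitle

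\section{Introduction}
The critical values of the twisted $L$-functions of a cusp form are finite linear combinations of its periods, and this is the main reason for studying how periods are distributed. Over $\C$ their distribution at the cusps of a fixed denominator is now understood, by Nordentoft \cite{No} in weight $k\geq4$ and by Kim and Lee \cite{KL} in weight $2$. Selmer groups, however, are governed by the \emph{divisibility} of the critical values. For that one has to understand the periods modulo a prime $\ell$. Equidistribution modulo $\ell$ is known in weight $2$ after an average over the denominator \cite{LS,CN}, but such an average says nothing about the denominators $p^n$ of Iwasawa theory.

There are two basic questions about twists of $p$-power conductor. For $\ell=p$, Greenberg \cite{Gr} conjectured that the $\mu$-invariant vanishes when the residual representation is irreducible (see \cite{EPW} for general weights and branches). For $\ell\neq p$ one expects almost all twisted values to be $\ell$-adic units, which would refine Rohrlich's non-vanishing theorem \cite{Ro}. He and Yan \cite{HY} recently answered both questions in weight $2$ for $p=2,3$, and reduced the case $p\geq5$ to an open conjecture. In this paper we obtain unconditional answers at $p=5$, in every level and every even weight, for the twists of one parity (Theorems \ref{mu} and \ref{wash}, the latter under a congruence condition on $\ell$). We fall short of the full conjectures: the other parity, which contains Greenberg's original case, is only half settled (see Remark \ref{limits}).

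\subsection{A toy example}
For an odd primitive character $\chi$ modulo $p^n$ we have
$$L(\chi,0)=-\sum_{0<a<p^n}\chi(a)\,\frac{a}{p^n},$$
so the fractional parts $\{a/p^n\}$ play the role of periods. If the restriction $\eta\mapsto\eta^i$ of $\chi$ to the roots of unity $\mu_{p-1}\subset\Z_p^\times$ is fixed, then the $L$-values only see the sums
$$\sum_{\eta\in\mu_{p-1}}\eta^i\,\{a\eta/p^n\}.$$
For $p=3$ the two terms are related by the symmetry $a\mapsto-a$. For $p\geq5$ irrational $\eta$ occur, and one has to rule out cancellation between different terms. Ferrero and Washington \cite{FW,Wa} did so by showing that the digits of the numbers $a\eta$ are as independent as they can be. The period of a cusp form at $a\eta/p^n$ depends on the whole continued fraction of this number, and no comparable independence is known. Thus $5$ is the first prime at which the real difficulty is present.

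\subsection{The periods of holomorphic cusp forms}
Let $f=\sum a_f(n)e^{2\pi inz}\in\mathcal S_k(\Gamma_0(N))$ be a newform of even weight $k\geq2$ with Hecke field $K_f$. Fix an odd prime $\ell$ and a place $\fl$ of $\overline\Q\subset\C$ above $\ell$. \emph{We assume throughout that the residual representation $\overline\rho_f$ at $\fl$ is irreducible over $\overline\F_\ell$.}

For $r,s\in\PP$ and $P\in\Z[z]$ of degree at most $k-2$ we write
$$2\pi i\int_r^s f(z)P(z)\,dz=\Phi^+(r,s;P)\,\Omega^++\Phi^-(r,s;P)\,\Omega^-,$$
with $\Omega^+$ real, $\Omega^-$ purely imaginary and $\Phi^\pm(r,s;P)\in K_f$. This is possible by theorems of Manin and Shimura \cite{Ma,Sh}. We scale $\Omega^\pm$ so that for each sign the values of $\Phi^\pm$ are integral at $\fl$ and one of them is a unit (see \cite[Section 2]{PW}). For $0\leq j\leq k-2$ put
$$[a/m]^\pm_j:=\Phi^\pm(a/m,\infty;(mz-a)^j),\qquad \varphi^\pm(r):=\Phi^\pm(r,\infty;1).$$
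If $\chi$ is primitive modulo $m$ and $\pm=(-1)^j\chi(-1)$, the Mellin transform gives
\begin{equation}\label{birch}
L^{\alg}(f,\chi,j+1):=-\frac{j!\,m^j\,\tau(\chi)L(f,\overline\chi,j+1)}{(-2\pi i)^j\,\Omega^\pm}=\sum_{a\bmod m}\chi(a)[a/m]_j^\pm .
\end{equation}

Let $p$ be an odd prime and $\omega$ a character modulo $p$ of order $p-1$. If $\ell=p$ we take $\omega(a)\equiv a \pmod\fl$. To a function $\varphi$ on $\Q/\Z$ we attach the elements
$$\theta_n(\varphi,i):=\sum_{a\in(\Z/p^n\Z)^\times}\omega^i(a)\,\varphi(a/p^n)\,\sigma_a$$
of the group ring of $(\Z/p^n\Z)^\times/\mu_{p-1}$, where $\sigma_a$ is the class of $a$. For $\varphi=\varphi^\pm$ these are the Mazur--Tate elements of $f$.

\subsection{Results for $\mu$-invariants}
Suppose that $\ell=p$ and that $f$ is \emph{ordinary}, meaning that $a_f(p)$ is a unit at $\fl$. Then $f$ has a $p$-adic $L$-function with $p-1$ branches $L_p(f,\omega^i)$, each a power series with integral coefficients (see Section \ref{padic}). The equality $\mu(f,\omega^i)=0$ means that $L_p(f,\omega^i)$ is non-zero modulo $\fl$. Our main result is the following.

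\begin{thm}\label{mu}
Let $\ell=p=5$ and let $f$ be ordinary. Then
$$\mu(f,\omega^i)=0\quad\text{for both classes $i \bmod 4$ with } i\equiv k/2\pmod 2,$$
and also for at least one of the two remaining classes.
\end{thm}

So the theorem covers the trivial branch when $4\mid k$, and both odd branches when $k=2$. Together with the work of Kato it has the following consequence.

\begin{cor}\label{selmer}
Let $E/\Q$ be an elliptic curve with good ordinary reduction at $5$ and surjective Galois representation on $E[5]$.
\begin{enumerate}[(i)]
\item The part of the Pontryagin dual of $\mathrm{Sel}_{5^\infty}(E/\Q(\mu_{5^\infty}))$ on which complex conjugation acts by $-1$ is finitely generated over $\Z_5$.
\item For a set of squarefree $D$ of relative lower density at least $1/6$, the twist $E^{(D)}$ satisfies Conjecture A of Coates and Sujatha \cite{CS} at $5$: its dual fine Selmer group over the cyclotomic $\Z_5$-extension of $\Q$ is finitely generated over $\Z_5$.
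\end{enumerate}
\end{cor}

In weight $2$ there is a version with no hypothesis at $5$.

\begin{thm}\label{MT}
Let $\ell=p=5$ and $k=2$. Then $\theta_n(\varphi^-,i)\not\equiv0\pmod\fl$ for $i=1,3$ and all sufficiently large $n$.
\end{thm}

\begin{remark}
For an elliptic curve with good supersingular reduction at $5$, the element $\theta_n(\varphi^-,i)$ is an integral multiple of the image of one of Pollack's two signed $L$-functions, chosen by the parity of $n$ \cite[Proposition 6.18]{Po}. Hence both signed $\mu$-invariants vanish on the odd branches.
\end{remark}

\begin{remark}
Geng and Zhai \cite{GZ} proved Greenberg's conjecture for a fixed elliptic curve at all sufficiently large primes, and \cite{New} extends their work to newforms and abelian base fields. There the prime is large in terms of the form, whereas here the prime is fixed and the form is arbitrary. For residually reducible elliptic curves see Lin and Yin \cite{LY}.
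\end{remark}

\subsection{Results for primes $\ell\neq5$}
When $\ell\neq p$ we will assume that
\begin{equation}\label{weight}
k=2,\qquad\text{or}\qquad \ell\nmid N\ \text{ and }\ \ell\geq k-1 .
\end{equation}
Let $Q$ be the size of the residue field of $K_f$ at $\fl$.

\begin{thm}\label{wash}
Let $\ell\neq2,5$ satisfy \eqref{weight}, and suppose that $Q\not\equiv\pm1\pmod{20}$. Then $L^{\alg}(f,\chi,k/2)$ is a unit at $\fl$ for all but finitely many odd primitive characters $\chi$ of $5$-power conductor.
\end{thm}

\begin{remark}
For an elliptic curve the theorem applies to every $\ell\not\equiv\pm1\pmod{20}$, other than $2$ and $5$, for which $E[\ell]$ is irreducible. For Ramanujan's $\Delta$ it applies to every $\ell\geq11$ with $\ell\not\equiv\pm1\pmod{20}$ and $\ell\neq691$. In both cases these are three quarters of all primes.
\end{remark}

\subsection{Results for general $p$}
The theorems above rest on a statement which holds in every cyclotomic tower, but which does not specify the branch.

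\begin{thm}\label{general}
Let $p$ be an odd prime.
\begin{enumerate}[(i)]
\item If $\ell=p$ and $f$ is ordinary, then $\mu(f,\omega^i)=0$ for some even $i$ and for some odd $i$.
\item Let $\ell\nmid p(p-1)$ satisfy \eqref{weight}, and let $0\leq j\leq k-2$. For all but finitely many primitive $\chi$ whose order and conductor are powers of $p$, the value $L^{\alg}(f,\chi\omega^i,j+1)$ is a unit at $\fl$ for some even $i$ and for some odd $i$.
\end{enumerate}
\end{thm}

For $p=5$ there are two branches of each parity. We show that for one parity they are exchanged by a symmetry that preserves divisibility by $\fl$. For $\ell=5$ this symmetry is the functional equation combined with a congruence between the two extreme periods. For $\ell\neq5$ it is the functional equation combined with Frobenius.

\begin{remark}
The approach to non-vanishing modulo $\ell$ through generators of homology is due to Ash and Stevens \cite{AS}. It was developed for cyclotomic twists and $\mu$-invariants by Kim and Sun \cite{KS}. Theorem \ref{general} is deduced from Theorem \ref{key}, which says that a modular symbol is not constant on the fractions $a/p^n$ with $a$ in a fixed residue class. That statement is not new, as it follows from the stronger surjectivity theorem of He and Yan \cite[Theorem 1.4]{HY}. We give a different and short proof, which avoids their use of adelic central extensions.
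\end{remark}

\begin{remark}\label{limits}
For $k=2$ our symmetries fix each of $\omega^0$ and $\omega^2$, and we cannot say which of these two branches has $\mu=0$. In particular we do not prove Greenberg's conjecture for the trivial branch of an elliptic curve at $5$. For $p\geq7$ the symmetries are transitive on neither parity. The remaining cases would follow from \cite[Conjecture 1.2]{HY}, which we do not prove.
\end{remark}

\section{Preliminaries and Background}
We collect what we need about periods, $p$-adic $L$-functions and groups generated by unipotent matrices.

\subsection{Relations between periods}
We drop the sign from $\Phi^\pm$ when it plays no role. For $\gamma=\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}$ put $(P|\gamma)(z)=(cz+d)^{k-2}P(\gamma z)$. A change of variables gives
\begin{equation}\label{inv}
\Phi(\gamma r,\gamma s;P)=\Phi(r,s;P|\gamma),\qquad\gamma\in\Gamma_0(N),
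\end{equation}
and for every prime $q$,
\begin{equation}\label{hecke}
a_f(q)\Phi(r,s;P)=\sum_{b\bmod q}\Phi\Big(\frac{r+b}q,\frac{s+b}q;P(qz-b)\Big)+\mathbf 1_N(q)\,\Phi\big(qr,qs;q^{k-2}P(z/q)\big).
\end{equation}
Here $\mathbf 1_N$ is the principal character modulo $N$, and $b$ runs over any system of residues. Since $f$ has real coefficients we also have
\begin{equation}\label{parity}
\Phi^\pm(-r,-s;P(-z))=\pm\Phi^\pm(r,s;P).
\end{equation}

The next lemma is the classical functional equation of the additive twists (compare \cite[Chapter I]{MTT}).

\begin{lemma}\label{FE}
Write $N=Mp^s$ with $p\nmid M$, and let $\epsilon=\pm1$ be the eigenvalue of $f$ under the Atkin--Lehner involution $W_M$. If $n\geq\max(1,s)$ and $Maa^*\equiv-1\pmod{p^n}$, then
$$[a/p^n]^\pm_j=(-1)^{j+1}\epsilon\,M^{k/2-1-j}\,[a^*/p^n]^\pm_{k-2-j}.$$
\end{lemma}

\begin{proof}
Choose $b\in\Z$ with $Maa^*+bp^n=-1$. The matrix $W=\begin{psmallmatrix}Ma&b\\Mp^n&-Ma^*\end{psmallmatrix}$ has determinant $M$ and represents $W_M$. It sends $\infty$ to $a/p^n$ and $a^*/p^n$ to $\infty$. With $J=M(p^nz-a^*)$ we have
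$$f(Wz)\,d(Wz)=\epsilon M^{1-k/2}J^{k-2}f(z)\,dz,\qquad p^nWz-a=-1/J.$$
Substitute these in the integral from $a/p^n$ to $\infty$ and take real and imaginary parts.
\end{proof}

\subsection{Background on $p$-adic $L$-functions}\label{padic}
Let $\ell=p$ and let $f$ be ordinary. Let $\alpha$ be the unit root of $X^2-a_f(p)X+\mathbf 1_N(p)p^{k-1}$, and put
$$\varphi_\alpha^\pm(r):=\varphi^\pm(r)-\mathbf 1_N(p)\,p^{k-2}\alpha^{-1}\varphi^\pm(pr).$$
Take $\pm=(-1)^i$. By \eqref{hecke} the elements $\alpha^{-n}\theta_n(\varphi^\pm_\alpha,i)$, $n\geq1$, are compatible under the projection maps. Their limit is the branch $L_p(f,\omega^i)$ of \cite{MTT}. Thus
\begin{equation}\label{mucrit}
\mu(f,\omega^i)=0\quad\Longleftrightarrow\quad\theta_n(\varphi_\alpha^\pm,i)\not\equiv0\pmod\fl\ \text{ for some } n .
\end{equation}

\subsection{Groups generated by unipotent matrices}
We write
$$u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad v(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix},\qquad d(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}.$$
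As usual $\Gamma(L)$ is the principal congruence subgroup of $\SL_2(\Z)$. For a prime $q\nmid L$ we let $\Gamma_q(L)$ be the group of matrices in $\SL_2(\Z[1/q])$ congruent to $1$ modulo $L$. By strong approximation $\Gamma(L)$ is dense in $\SL_2(\Z_q)$ and $\Gamma_q(L)$ is dense in $\SL_2(\Q_q)$. Our main external input is the following theorem.

\begin{thm}[Vaserstein, Liehl, Serre]\label{vas}
Let $q$ be a prime and $L\geq1$. The group generated by $u(L\Z[1/q])$ and $v(L\Z[1/q])$ contains $\Gamma(L')$ for some $L'$.
\end{thm}

Indeed this group has finite index in $\SL_2(\Z[1/q])$ by \cite{Va,Li}, and every subgroup of finite index is a congruence subgroup by \cite{Me,Se}.

\section{On the reduction of the periods at the cusps $a/p^n$}
In this section $p$ is any prime, possibly equal to $\ell$, and $R=\Z[1/p]$.

\subsection{A space of symbols}
A \emph{symbol of level $L$} is a function $\varphi:\PP\to\overline\F_\ell$ such that $\varphi\circ\gamma-\varphi$ is constant for each $\gamma\in\Gamma(L)$. Note that if $\varphi\circ g-\varphi$ is constant and $g$ fixes a cusp, then $\varphi\circ g=\varphi$. In particular a symbol of level $L$ is invariant under $u(L\Z)$ and $v(L\Z)$.

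Let $q\equiv1\pmod L$ be a prime. The integral matrices of determinant $q$ which are congruent to $1$ modulo $L$ form $q+1$ cosets $\Gamma(L)\beta$. They are represented by $\begin{psmallmatrix}q&0\\0&1\end{psmallmatrix}$ and the matrices $\begin{psmallmatrix}1&Lb\\0&q\end{psmallmatrix}$ with $0\leq b<q$. We put $T_q\varphi=\sum_\beta\varphi\circ\beta$. Up to a constant this depends neither on the representatives nor on $L$.

Let $\V$ be the vector space of symbols $\varphi$ which have a level $L$ such that $T_q\varphi-a_f(q)\varphi$ is constant for all primes $q\equiv1\pmod L$. The goal of this section is the following.

\begin{thm}\label{key}
Let $\varphi\in\V$ be non-constant, let $e\geq1$, and let $a_0$ be an integer prime to $p$. For all sufficiently large $n$ the function $a\mapsto\varphi(a/p^n)$ is non-constant on the integers $a\equiv a_0\pmod{p^e}$.
\end{thm}

We begin with two standard properties of $\V$.

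\begin{lemma}\label{basic}
Let $\varphi\in\V$.
\begin{enumerate}[(i)]
\item We have $\varphi\circ g\in\V$ for all $g\in\GL_2(\Q)$.
\item If $\varphi$ is invariant under a congruence subgroup of $\SL_2(\Z)$, then it is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be as in the definition of $\V$.

(i) We may take $g$ integral, with $|\det g|=D$. Conjugation by $g$ sends an integral matrix congruent to $1$ modulo $LD$ to one congruent to $1$ modulo $L$. So $\varphi\circ g$ has level $LD$. If $q\equiv1\pmod{LD}$, then $g\in\GL_2(\Z_q)$, and hence conjugation sends coset representatives for level $LD$ to inequivalent representatives for level $L$. Therefore $T_q(\varphi\circ g)=(T_q\varphi)\circ g$ up to a constant.

(ii) Enlarge $L$ so that $N\ell\mid L$ and $\varphi$ is invariant under $\Gamma(L)$. Then for coprime $x,y$ the value $\varphi(x/y)$ depends only on $(x,y)$ modulo $L$. If $q\equiv1\pmod L$, each vector $\beta(x,y)^T$ is congruent to $(x,y)^T$ and has content $1$ or $q$. Hence $T_q\varphi=(q+1)\varphi=2\varphi$.

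If $\varphi$ is non-constant, it follows that $a_f(q)\equiv2\pmod\fl$ for all these $q$. By the theorems of Chebotarev and Brauer--Nesbitt, the restriction of $\overline\rho_f$ to the Galois group of $\Q(\mu_L)$ then has trivial semisimplification. This restriction is semisimple, since the subgroup is normal. So $\overline\rho_f$ has abelian image, which contradicts irreducibility.
\end{proof}

The next lemma contains two forms of Ihara's lemma, proved in the manner of Ribet \cite{Ri}.

\begin{lemma}\label{ihara}
A symbol $\varphi\in\V$ is constant in each of the following cases.
\begin{enumerate}[(i)]
\item The functions $r\mapsto\varphi(p^jr)$, $j\in\Z$, are linearly dependent.
\item The symbol has level $L$, and $\varphi\circ v(y)-\varphi$ is constant for some $y\in\Q$ whose denominator is divisible by a prime $q\nmid L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A linear dependence gives a linear recurrence in $j$. So the functions span a space of finite dimension, and they have a common level $L$. Their invariance under $u(L)$ and $v(L)$ says that $\varphi$ is invariant under $u(p^jL)$ and $v(p^{-j}L)$ for all $j$. Now apply Theorem \ref{vas} and Lemma \ref{basic}(ii).

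(ii) Replacing $y$ by an integral multiple, we may assume that $y=LA/q$ with $A\in\Z$ prime to $q$. Let $G\subset\Gamma_q(L)$ be generated by $\Gamma(L)$ and $v(y)$. The closure of $G$ in $\SL_2(\Q_q)$ strictly contains the maximal subgroup $\SL_2(\Z_q)$, so $G$ is dense. As $G$ contains $\Gamma_q(L)\cap\SL_2(\Z_q)=\Gamma(L)$, we get $G=\Gamma_q(L)$. Every element of $G$ preserves $\varphi$ up to a constant, so the unipotent ones preserve $\varphi$. We conclude as in (i).
\end{proof}

\subsection{A folding identity}
The following identity expresses the values of $\varphi$ at one large denominator through the values of a second symbol at all the small denominators. It is a form of the folding lemma for continued fractions \cite{PS}. An inversion is used for the same purpose in \cite{HY}.

\begin{lemma}\label{fold}
Let $\varphi$ be a symbol of level $Lp^s$ with $p\nmid L$. Let $b\geq1$ be prime to $p$, let $n_0\geq s$, and put
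$$\varphi'=\varphi\circ v(p^{n_0}/b)-\varphi .$$
Then $\varphi'$ has level $Lb^2p^s$. For each $g\in\Gamma_p(Lb^2)$ we have
$$\varphi'(g0)-\varphi'(g\infty)=\varphi(g\infty)-\varphi\big(g(b/p^n)\big)$$
for all sufficiently large $n$ with $p^n\equiv p^{n_0}\pmod{Lb}$.
\end{lemma}

\begin{proof}
Put $y=p^{n_0}/b$ and $y_n=p^n/b$. Conjugation by $v(y)$ maps $\Gamma(Lb^2p^s)$ into $\Gamma(Lp^s)$, which gives the level. It also maps $\Gamma_p(Lb^2)$ into $\Gamma_p(L)$. Consider
$$\gamma=v(y)\cdot g\,v(-y_n)\,g^{-1}=\big(v(y)\,g\,v(-y)\big)\cdot v(y-y_n)\cdot g^{-1}.$$
The second expression shows that $\gamma\in\Gamma_p(L)$. The first shows that for large $n$ the matrix $\gamma$ is $p$-integral and congruent to $1$ modulo $p^s$, because $y_n\to0$ in $\Q_p$. Thus $\gamma\in\Gamma(Lp^s)$.

We have $v(y)g=\gamma gv(y_n)$, and $v(y_n)$ fixes $0$ and sends $\infty$ to $b/p^n$. Therefore
$$\varphi(v(y)g0)-\varphi(v(y)g\infty)=\varphi(g0)-\varphi\big(g(b/p^n)\big).$$
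Subtracting $\varphi(g0)-\varphi(g\infty)$ from both sides gives the identity.
\end{proof}

\subsection{Proof of non-constancy}
We first treat all the denominators $p^n$ together.

\begin{prop}\label{all}
If $\varphi\in\V$ is constant on $LR$ for some $L\geq1$, then $\varphi$ is constant.
\end{prop}

\begin{proof}
We may assume that $L\geq2$, that $p\nmid L$, and that $\varphi$ has level $Lp^s$ with $s\geq1$. We write $|\cdot|$ for the $p$-adic absolute value, with $|\infty|=\infty$. Let $K\subset\SL_2(\Z_p)$ be the principal congruence subgroup of level $p^s$. For $g\in\Gamma_p(L)$ put
$$\langle g\rangle=\varphi(g0)-\varphi(g\infty).$$
This is left invariant under $\Gamma_p(L)\cap K=\Gamma(Lp^s)$. By density it extends uniquely to a left $K$-invariant, and so locally constant, function on $\SL_2(\Q_p)$.

Choose $\nu\geq1$ with $p^\nu\equiv1\pmod L$, and consider the open subgroup $A=p^{\nu\Z}(1+p^s\Z_p)$ of $\Q_p^\times$. The matrix $d(p^\nu)\in\Gamma_p(L)$ fixes $0$ and $\infty$, so $\langle gd(p^\nu)\rangle=\langle g\rangle$. By hypothesis $\langle u(x)\rangle=\langle1\rangle$. By continuity these identities hold for all $g\in\SL_2(\Q_p)$ and $x\in\Q_p$. Hence
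\begin{equation}\label{good}
\langle h\rangle=\langle1\rangle\quad\text{if $h$ has first column $(\sigma,\sigma')^T$ with $\sigma\in A$ and $\sigma'\in p^s\sigma\Z_p$,}
\end{equation}
because such an $h$ lies in $K\,u(\Q_p)\,d(p^{\nu\Z})$.

\medskip
\noindent\textbf{Step 1.} \emph{Let $g\in\SL_2(\Q_p)$ have second column $(\sigma,\sigma')^T$ with $\sigma'\in p^s\sigma\Z_p$, and let $x\in-\sigma A$. Then $\langle gu(x)\rangle=\langle g\rangle$.}

The conditions on $(g,x)$ are open, so we may take $g\in\Gamma_p(L)$ and $x\in LR$. There are arbitrarily large $j$ such that $\lambda=p^{\nu j}$ satisfies $y:=(\lambda-1)/x\in LR$. Following Steinberg's relation in $\SL_2$, we compare the two elements
$$h_1=g\,u(x)\,v(y),\qquad h_2=g\,v(y/\lambda)$$
of $\Gamma_p(L)$. Their first columns are $g(\lambda,y)^T$ and $\lambda^{-1}g(\lambda,y)^T$, so $h_1\infty=h_2\infty$. Also $h_10=gu(x)0$ and $h_20=g0$. It follows that
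$$\langle gu(x)\rangle-\langle g\rangle=\varphi(gu(x)0)-\varphi(g0)=\langle h_1\rangle-\langle h_2\rangle .$$
As $j\to\infty$ the vector $g(\lambda,y)^T$ tends $p$-adically to $-x^{-1}(\sigma,\sigma')^T$, which satisfies the open condition in \eqref{good}. That condition is unchanged on scaling by $\lambda\in A$. So $\langle h_1\rangle=\langle h_2\rangle=\langle1\rangle$ for large $j$.

\medskip
\noindent\textbf{Step 2.} \emph{Let $g\in\SL_2(\Q_p)$ with $|g\infty|\geq p^s$, and let $x\in\Q_p$. Then $\langle gu(x+w)\rangle=\langle gu(w)\rangle$ whenever $|w|$ is large enough.}

We have $g\in Kd(t)u(z_0)$ for some $t$ and $z_0$. Put $F(z)=\langle d(t)u(z)\rangle$. The second column of $d(t)u(z)$ is $(tz,t^{-1})^T$. So Step 1 gives $F(z'')=F(z)$ if $|t^2z|\geq p^s$ and $z''-z\in-tzA$.

Let $z,z'$ lie in one coset of $A$, with $|t^2z|,|t^2z'|\geq p^s$. For $z''\in-tzA$ of sufficiently large absolute value, both $z''-z$ and $z''-z'$ lie in $-tzA=-tz'A$. Hence $F(z)=F(z'')=F(z')$. This applies to $z=z_0+w$ and $z'=z_0+x+w$ once $|w|$ is large.

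\medskip
\noindent\textbf{Step 3.} Choose a prime $q\nmid Lp$, and put
$$b=Lq,\qquad L'=Lb^2,\qquad\varphi'=\varphi\circ v(p^s/b)-\varphi\in\V .$$
Since $u(b/p^n)\in\Gamma_p(L)$, Lemma \ref{fold} says that $\varphi'(g0)-\varphi'(g\infty)=-\langle gu(b/p^n)\rangle$ for $g\in\Gamma_p(L')$ and suitable large $n$. We apply this to $g$ and to $gu(x)$ with the same $n$, and use Step 2. The result is
\begin{equation}\label{star}
\varphi'(gu(x)0)=\varphi'(g0)\qquad\text{for } g\in\Gamma_p(L'),\ |g\infty|\geq p^s,\ x\in L'R .
\end{equation}

\medskip
\noindent\textbf{Step 4.} Let $G\subset\Gamma_p(L')$ be generated by $u(L'R)$ and $v(L'R)$. \emph{We claim that $\varphi'$ is constant on $X=\{r\in G0: |r|\geq p^s\}$.}

Let $r,r'\in X$. Since the matrices $v(y)$ fix $0$, there is a chain $r=r_0,\dots,r_m=r'$ with
$$r_{i-1}=g_i0,\qquad r_i=g_iu(x_i)0,\qquad g_i\in G,\quad x_i\in L'R .$$
The diagonal entries of elements of $G$ are congruent to $1$ modulo $L'$ and hence non-zero. So $g_i\infty\neq0$ and $r,r'\neq\infty$. Write $r=a/c$ and $r'=a'/c'$ in lowest terms. Then $p^s$ divides $c$ and $c'$, and $p\nmid aa'$.

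Take $\delta=d(p^{-j})$ with $p^j\equiv1\pmod{L'aa'}$. Then $\delta\in\Gamma_p(L')$ acts on $\PP$ as multiplication by $p^{-2j}$. For large $j$ we have $|\delta g_i\infty|\geq p^s$ for all $i$, and \eqref{star} gives $\varphi'(\delta r)=\varphi'(\delta r')$. On the other hand, as in Mennicke's argument \cite{Me},
$$\delta r=\frac{a}{p^{2j}c}=v(y)r,\qquad y=\frac{(p^{2j}-1)c}{a}\in L'p^s\Z .$$
Since $\varphi'$ has level $L'p^s$, we get $\varphi'(\delta r)=\varphi'(r)$, and likewise for $r'$. This proves the claim.

\medskip
The set $X$ contains $L'/p^s$. It is stable under $G\cap\Gamma(L'p^s)$, which is a congruence subgroup by Theorem \ref{vas}. For $\gamma$ in this subgroup the constant $\varphi'\circ\gamma-\varphi'$ vanishes on $X$, so it is zero. Thus $\varphi'$ is constant by Lemma \ref{basic}(ii), and then $\varphi$ is constant by Lemma \ref{ihara}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
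Suppose that $\varphi(a/p^n)$ is constant on $a\equiv a_0\pmod{p^e}$ for each $n$ in an infinite set $S$. Let $\varphi$ have level $Lp^s$ with $p\nmid L$. Choose a positive $b\equiv a_0\pmod{p^e}$ which is divisible by a prime $q\nmid Lp$. After shrinking $S$ we may assume that $p^n\equiv p^{n_0}\pmod{Lb}$ for all $n\in S$, with a fixed $n_0\geq s$. Let $\varphi'\in\V$ be as in Lemma \ref{fold}.

For $x\in Lb^2R$ we apply that lemma with $g=u(x)$ and with $g=1$. For large $n\in S$ this gives
$$\varphi'(x)-\varphi'(0)=\varphi\Big(\frac b{p^n}\Big)-\varphi\Big(\frac{b+p^nx}{p^n}\Big)=0,$$
since $b+p^nx$ is then an integer congruent to $a_0$ modulo $p^e$. By Proposition \ref{all} the symbol $\varphi'$ is constant. By Lemma \ref{ihara}(ii) so is $\varphi$, a contradiction.
\end{proof}

\section{On the divisibility of the twisted $L$-values}
We now apply Theorem \ref{key} to symbols made from the periods of $f$. From here on $p$ is odd, and a bar over $\Phi$ or $\varphi$ denotes reduction modulo $\fl$. For either sign let $\mathcal K^\pm$ be the space of $P\in\F_\ell[z]$ of degree at most $k-2$ such that $\overline\Phi^\pm(r,s;P)=0$ for all $r,s$. By our normalization it is a proper subspace. If $\ell\nmid N$, it is stable under $\SL_2(\F_\ell)$ by \eqref{inv}.

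\subsection{The case $\ell=p$}

\begin{lemma}\label{nonzero}
If $k=2$ or $f$ is ordinary, then $\overline\varphi^\pm$ is a non-constant element of $\V$. If $f$ is ordinary, the same holds for $\overline\varphi^\pm_\alpha$.
\end{lemma}

\begin{proof}
For $\gamma\in\Gamma(Np)$ we have $1|\gamma\equiv1\pmod p$. So $\overline\varphi^\pm$ is a symbol of level $Np$ by \eqref{inv}, and it lies in $\V$ by \eqref{hecke}. It is constant exactly when $1\in\mathcal K^\pm$, which is impossible for $k=2$.

Let $k>2$ and let $f$ be ordinary. Then $p\nmid N$, since otherwise $a_f(p)\in\{0,\pm p^{k/2-1}\}$. If $1\in\mathcal K^\pm$, then also $z^{k-2}\in\mathcal K^\pm$. For $q=p$ every polynomial on the right of \eqref{hecke} is congruent to a multiple of $1$ or of $z^{k-2}$. We would get $a_f(p)\overline\Phi^\pm=0$, a contradiction.

Finally $\overline\varphi_\alpha^\pm\in\V$ by Lemma \ref{basic}(i). It vanishes at $\infty$, and it is not identically zero by Lemma \ref{ihara}(i).
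\end{proof}

\begin{prop}\label{branches}
Let $\varphi$ be one of the symbols in Lemma \ref{nonzero}, of sign $\pm$. For all sufficiently large $n$ the set
$$I_n=\{i \bmod (p-1):\ \theta_n(\varphi,i)\neq0\}$$
is non-empty, consists of classes with $(-1)^i=\pm1$, and is stable under $i\mapsto k-2-i$.
\end{prop}

\begin{proof}
By Theorem \ref{key} the function $a\mapsto\varphi(a/p^n)$ on $(\Z/p^n\Z)^\times$ is non-zero for large $n$. As $p-1$ is invertible in $\overline\F_p$, Fourier inversion on $\mu_{p-1}$ shows that $I_n$ is non-empty. The parity condition follows from \eqref{parity}.

Since $(p^nz-a^*)^{k-2}\equiv(a^*)^{k-2}\pmod p$, the two extreme periods satisfy the congruence
$$[a^*/p^n]^\pm_{k-2}\equiv(a^*)^{k-2}\,[a^*/p^n]^\pm_0\pmod\fl,$$
as in \cite{Ma}. So for $\varphi=\overline\varphi^\pm$ and large $n$, Lemma \ref{FE} with $j=0$ gives
\begin{equation}\label{FEmod}
\varphi(a/p^n)=C\,(a^*)^{k-2}\varphi(a^*/p^n),\qquad C=-\epsilon M^{k/2-1}\in\F_p^\times .
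\end{equation}
The same holds for $\overline\varphi_\alpha^\pm$. Indeed for $k>2$ the two symbols coincide, and for $k=2$ we use \eqref{FEmod} for both $n$ and $n-1$. Substituting $a=-(Ma^*)^{-1}$ we find
$$\theta_n(\varphi,i)=C\,(-M)^{-i}\,\sigma_M^{-1}\sum_{a^*}(a^*)^{k-2-i}\,\varphi(a^*/p^n)\,\sigma_{a^*}^{-1}.$$
The last sum is the image of $\theta_n(\varphi,k-2-i)$ under the involution $\sigma\mapsto\sigma^{-1}$ of the group ring. This proves the symmetry.
\end{proof}

\begin{proof}[Proof of Theorems \ref{general}(i), \ref{mu} and \ref{MT}]
Theorem \ref{general}(i) follows from \eqref{mucrit} and Proposition \ref{branches}, applied to $\overline\varphi_\alpha^+$ and to $\overline\varphi_\alpha^-$.

Now let $p=5$ and take the sign $(-1)^{k/2}$. If $i\equiv k/2\pmod2$, then $2i\equiv k\pmod4$, and so
$$k-2-i\equiv i+2\pmod 4 .$$
Thus the involution exchanges the two classes of this parity, and the non-empty set $I_n$ contains both. For $\overline\varphi^\pm_\alpha$ this is the first assertion of Theorem \ref{mu}, and the second is contained in Theorem \ref{general}(i). For $k=2$ and the symbol $\overline\varphi^-$ it is Theorem \ref{MT}.
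\end{proof}

\begin{proof}[Proof of Corollary \ref{selmer}]
Let $f$ be the newform of $E$. Since $E[5]$ is irreducible and $5\nmid N$, we may take the N\'eron periods as $\Omega^\pm$ (see \cite[Section 3]{GV}). Surjectivity modulo $5$ implies that the $5$-adic representation is surjective.

Decompose the dual Selmer group over $\Q(\mu_{5^\infty})$ into eigenspaces $X_i$ for the characters $\omega^i$. Under our hypotheses Kato \cite[Theorem 17.4]{Ka} proved that each $X_i$ is a finitely generated torsion module over $\Z_5[[T]]$, whose characteristic ideal contains the corresponding branch of the $5$-adic $L$-function. So $X_i$ is finitely generated over $\Z_5$ when that branch has $\mu=0$. (Conventions may replace $i$ by $-i$, which makes no difference here.) By Theorem \ref{mu} this applies to $X_1$ and $X_3$, which proves (i), and to one of $X_0$ and $X_2$.

The fine Selmer groups of $E$ and $E^{(5)}$ over the $\Z_5$-extension inject into the duals of $X_0$ and $X_2$ respectively, because $\Q(\mu_{5^\infty})$ has degree $4$ over that field. So one of these two curves satisfies Conjecture A. The hypotheses on $E$ are inherited by $E^{(D)}$ for squarefree $D$ prime to $5$. Hence each pair $\{D,5D\}$ contains a twist satisfying the conjecture. The number of such pairs in $[-Y,Y]$ is asymptotic to $1/6$ of the number of squarefree integers there, which proves (ii).
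\end{proof}

\subsection{The case $\ell\neq p$}
Assume \eqref{weight}. Fix $j$ and a parity $\delta=\pm1$ for the characters, and let $\Phi$ have the sign $(-1)^j\delta$. We define
$$\psi(r):=\overline\Phi(\ell r,\infty;z^j)\in\F_Q .$$
Conjugation by $r\mapsto\ell r$ carries $u(1)$ and $\Gamma(N\ell^2)$ into $\Gamma_0(N)\cap\Gamma(\ell)$. So by \eqref{inv} the function $\psi$ has period $1$ and is a symbol of level $N\ell^2$. By \eqref{parity} we have $\psi(-r)=\delta\psi(r)$. Taking the residues $b$ in \eqref{hecke} to be multiples of $\ell$, we get for all primes $q\neq\ell$ that
\begin{equation}\label{heckepsi}
a_f(q)\psi(r)=q^j\sum_{b\bmod q}\psi\Big(\frac{r+b}q\Big)+\mathbf 1_N(q)\,q^{k-2-j}\psi(qr).
\end{equation}
Thus $\psi\in\V$.

Moreover $\mathcal K^\pm=0$. This is clear for $k=2$, and otherwise it holds because $\mathrm{Sym}^{k-2}$ is an irreducible representation of $\SL_2(\F_\ell)$ for $k-2\leq\ell-1$. Hence $\psi$ is non-constant.

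Finally, for a character $\xi$ modulo $p^n$ put
$$S(\xi):=\sum_{a\bmod p^n}\xi(a)\psi(a/p^n)\in\overline\F_\ell,\qquad\text{so that}\quad S(\xi^Q)=S(\xi)^Q .$$
If $\xi$ is primitive of parity $\delta$, then replacing $a$ by $\ell a$ in \eqref{birch} gives
\begin{equation}\label{LS}
L^{\alg}(f,\xi,j+1)\equiv\xi(\ell)\,p^{nj}S(\xi)\pmod\fl .
\end{equation}

\begin{proof}[Proof of Theorem \ref{general}(ii)]
We average over Galois conjugates, as in \cite{Wa,Si,HY}. Let $Q'>1$ be a power of $Q$ with $Q'\equiv1\pmod{p(p-1)}$, and let $p^e$ be the exact power of $p$ dividing $Q'-1$.

Suppose that for infinitely many $n\geq2e$ there is a character $\chi$ of conductor $p^n$ and order $p^{n-1}$ such that $S(\chi\omega^i)=0$ for all $i$ with $(-1)^i=\delta$. Raising repeatedly to the power $Q'$, we see that $S(\chi^t\omega^i)=0$ for these $i$ and all $t\equiv1\pmod{p^e}$. These are exactly the characters modulo $p^n$ of parity $\delta$ which agree with $\chi$ on $1+p^{n-e}\Z$. On that subgroup $\chi(1+tp^{n-e})=\zeta^t$ for a primitive $p^e$-th root of unity $\zeta$. Since $\ell\nmid p(p-1)$, orthogonality of characters gives
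$$\sum_{t\bmod p^e}\zeta^t\,\psi\Big(\frac a{p^n}+\frac{at}{p^e}\Big)=0\qquad\text{for all $a$ prime to $p$.}$$
Passing to a subsequence, we may assume that $\zeta$ is independent of $n$.

For $a_0\in(\Z/p^e\Z)^\times$ consider the function
$$\psi_{a_0}(r)=\sum_{t\bmod p^e}\zeta^t\,\psi(r+a_0t/p^e),$$
which lies in $\V$ by Lemma \ref{basic}(i). For infinitely many $n$ it vanishes at all $a/p^n$ with $a\equiv a_0\pmod{p^e}$. By Theorem \ref{key} it is constant, and so it equals its value $0$ at $\infty$. Summing over $a_0$ and evaluating the Ramanujan sums, we obtain
$$p^e\psi(r)-p^{e-1}\sum_{b\bmod p}\psi(r+b/p)=0 .$$
We insert this into \eqref{heckepsi} with $q=p$ and with $pr$ in place of $r$. This gives
$$a_f(p)\psi(pr)=p^{j+1}\psi(r)+\mathbf 1_N(p)\,p^{k-2-j}\psi(p^2r).$$
As $p\neq0$ in $\overline\F_\ell$, Lemma \ref{ihara}(i) shows that $\psi$ is constant. This is a contradiction, and the theorem follows from \eqref{LS}.
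\end{proof}

\begin{proof}[Proof of Theorem \ref{wash}]
Take $p=5$, $j=k/2-1$ and $\delta=-1$, and let $n$ be large. Let $Z_n$ be the set of odd primitive characters $\xi$ modulo $5^n$ with $L^{\alg}(f,\xi,k/2)\equiv0\pmod\fl$. By \eqref{LS} it is stable under $\xi\mapsto\xi^Q$. Since $j=k-2-j$, Lemma \ref{FE} gives
$$L^{\alg}(f,\xi,k/2)=(-1)^{k/2}\epsilon\,\xi(-M)^{-1}L^{\alg}(f,\xi^{-1},k/2).$$
So $Z_n$ is also stable under $\xi\mapsto\xi^{-1}$.

The group $(\Z/20\Z)^\times/\{\pm1\}$ is cyclic of order $4$, and its element of order $2$ is the class of $11$. By hypothesis the class of $Q$ is non-trivial. Hence some $t_0=\pm Q^m$ with $m\geq1$ is congruent to $11$ modulo $20$. The integer $t=t_0^{5^n}$ then satisfies
$$t\equiv-1\pmod4,\qquad t\equiv1\pmod{5^n},$$
and $Z_n$ is stable under $\xi\mapsto\xi^t$.

Any $\xi\in Z_n$ has the form $\chi\omega^{\pm1}$ with $\chi$ of order $5^{n-1}$, and then $\xi^t=\chi\omega^{\mp1}$. So both odd twists of $\chi$ would lie in $Z_n$. For large $n$ this contradicts Theorem \ref{general}(ii). Thus $Z_n$ is empty.
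\end{proof}

\end{document}
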